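\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\reals}{\mathbf{R}}
\newcommand{\complex}{\mathbf{C}}
\newcommand{\Amap}{\mathcal{A}}
\newcommand{\py}{\operatorname{py}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\inprod}[2]{\langle #1,#2\rangle}
\newcommand{\bV}{\bar V}

\title{On dual uniqueness and the\\ Pythagoras number of ternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sum of squares decomposition of a polynomial is a feasible point of a semidefinite program (SDP), and the number of squares needed is the least rank of a feasible point. The Pythagoras number $\py(3,2d)$ is the worst case of this rank over real forms of degree $2d$ in three variables. Hilbert showed that $\py(3,4)=3$. In general the answer is known to be $d+1$ or $d+2$, and to our knowledge it has been determined only for $2d\le 12$.

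In this note, we prove that $\py(3,2d)=d+1$ for every $d\ge 2$. We also find the exact Pythagoras number for symmetric matrices of ternary forms, of every size and all degrees. For example, a biquadratic form in $m+3$ variables, $m\geq 2$, that is a sum of squares is a sum of $2m$ squares, and $2m$ may be needed.

The proof rests on generic uniqueness of dual variables. If low rank matrices did not reach every feasible right hand side, then at a generic boundary point of the set that they do reach, the Burer--Monteiro factorization would have an indefinite multiplier that is unique up to scale. A dimension count shows that no such multiplier exists.
\end{abstract}

\section{Introduction}\label{sec: intro}
Let $V$ be a space of real polynomials of dimension $n$, and let $\mathbf v$ be a column vector whose entries form a basis of $V$. A polynomial $f$ is a sum of squares of elements of $V$ exactly when the semidefinite program (SDP)
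\begin{equation}\label{gram}\tag{$\mathcal G$}
\begin{array}{ll}
\mbox{find} & X\\
\mbox{subject to} & \mathbf v^\top X\mathbf v=f\quad\text{and}\quad X\succeq 0
\end{array}
\end{equation}
is feasible. A feasible $X$ is a positive semidefinite (PSD) \emph{Gram matrix} of $f$, and $f$ is a sum of $r$ squares if and only if some feasible $X$ has rank at most $r$. The \emph{Pythagoras number} $\py(V)$ is the least $r$ such that every feasible instance of \eqref{gram} has a solution of rank at most $r$. It is therefore the smallest width at which the Burer--Monteiro factorization \cite{BM03} of \eqref{gram} loses no instance.

\paragraph{Ternary forms}
Let $R_d$ be the space of real forms of degree $d$ in $x,y,z$, and write $\py(3,2d)=\py(R_d)$. Setting $z=1$, this is also the Pythagoras number of bivariate polynomials of degree at most $2d$. Two squares always suffice for binary forms, so ternary forms are the first difficult case. The following is known.
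\begin{itemize}
\item Hilbert \cite{Hil88} proved in 1888 that three squares suffice for quartics, and $\py(3,4)=3$.
\item Choi, Lam and Reznick \cite{CLR95} began the study of all degrees through Gram matrices. Their upper bound, like the general rank bound for SDPs \cite{Bar95,Pat98}, is $2d+1$.
\item Scheiderer \cite{Sch17} proved that $d+1\le \py(3,2d)\le d+2$, where the upper bound comes from a theorem of Leep. He also proved $\py(3,6)=4$.
\item Blekherman, Dunbar and Sinn \cite{BDS24} proved $\py(3,2d)=d+1$ for $2d=8,10,12$, using the classification of Gorenstein algebras of height three.
\end{itemize}
Which of the two values is correct for $2d\ge 14$? We show that it is always the smaller one.

\begin{theorem}\label{thm: ternary}
For every $d\ge 2$, we have $\py(3,2d)=d+1$.
\end{theorem}

\paragraph{Matrices of ternary forms}
Theorem \ref{thm: ternary} is the $1\times1$ case of a result on matrices. Fix integers $d_1,\dots,d_m\ge0$. Suppose a symmetric $m\times m$ matrix factors as $G^\top G$, where column $i$ of $G$ has entries in $R_{d_i}$. We ask how many rows $G$ needs. With new variables $\xi_1,\dots,\xi_m$, the worst case is the Pythagoras number of $\bigoplus_i\xi_iR_{d_i}$.

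\begin{theorem}\label{thm: matrix}
If $d_1+\dots+d_m\ge2$, then
\[
\py\Big(\bigoplus_{i=1}^m\xi_iR_{d_i}\Big)=\sum_{i=1}^m(d_i+1).
\]
\end{theorem}

In the remaining cases, $d_1+\dots+d_m\le1$, Gram matrices are unique and $\py(V)=\dim V$. The choice $d_1=\dots=d_m=1$ shows that biquadratic forms in $m+3$ variables have Pythagoras number $2m$ for all $m\ge2$.

\paragraph{Simplicity and Pythagoras numbers}
Our approach has a parallel in the work of Ding and Udell \cite{DU21} on \emph{simple} SDPs. These have a surjective constraint map, strong duality, strict complementarity, and unique primal and dual solutions. An SDP is \emph{primal simple} if it has all these properties except possibly dual uniqueness. Building on \cite{AHO97}, they use two facts side by side. Uniqueness can be obtained for generic data, even if the constraint map is fixed and structured. On the other hand, dual uniqueness forces an inequality between dimensions, and a structured problem, such as matrix completion, may violate it.

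We play two analogous facts against each other. Suppose some feasible right hand side has no solution of rank at most $r$. We show that a generic point on the boundary of the set of sums of $r$ squares has a unique multiplier, up to scale. We then prove a dimension inequality that any unique multiplier must satisfy, and we derive a contradiction from it. For the matching lower bound, we write down a primal simple instance of \eqref{gram} together with its dual certificate.

\paragraph{Paper organization}
Section \ref{sec: general} states the general rank bound behind both theorems, and Section \ref{sec: notation} sets the notation. In Section \ref{sec: open}, we show that low rank matrices reach an open set of right hand sides. Section \ref{sec: generic} produces the unique multiplier, and Section \ref{sec: count} proves the dimension inequality. We combine them in Section \ref{sec: proof} to prove the rank bound. Section \ref{sec: lower} shows that the bound is attained, which completes the proofs of Theorems \ref{thm: ternary} and \ref{thm: matrix}.

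\subsection{A general rank bound}\label{sec: general}
We identify symmetric $n\times n$ matrices with the symmetric square $S^2V$. We write $u\odot v$ for the product in $S^2V$ and $uv$ for the product of polynomials. The PSD matrices of rank at most $r$ are the sums $\sum_{i=1}^rq_i\odot q_i$. The constraint map of \eqref{gram} is the multiplication map $\mu(u\odot v)=uv$.

Let $N$ and $W$ be finite dimensional spaces of real polynomials, in any number of variables. Suppose $V$ contains the span $NW$ of all products $aw$ with $a\in N$ and $w\in W$. Then the kernel of $\mu$ contains
\[
L(W):=\spn\big\{(aw)\odot(a'w')-(a'w)\odot(aw')\;:\;a,a'\in N,\ w,w'\in W\big\}.
\]
We call these spanning elements \emph{minors}, since they are the $2\times2$ minors of the multiplication table of $N$ and $W$.

\begin{theorem}\label{thm: general}
Suppose $\dim N=3$, $\dim W\ge2$, and $NW\subset V$. Then for every PSD $X\in S^2V$, there is a PSD $X'\in S^2V$ such that
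\[
X-X'\in L(W)\qquad\text{and}\qquad \rank(X')\le\dim V-\dim W.
\]
In particular, $\py(V)\le\dim V-\dim W$.
\end{theorem}

For ternary forms, we take $N=R_1$, $W=R_{d-1}$ and $V=R_d$. We need the extra generality even in this case, because the proof passes to subspaces of $V$ and $W$ by induction.

\subsubsection{Relationship with earlier techniques}
First, when $\dim N=2$, the minors define a cone over a rational normal scroll. Results on varieties of minimal degree then give $\py(V)\le\dim V-\dim W+1$ \cite{BPSV19,BSSV22}. This recovers the bound $d+2$. Theorem \ref{thm: general} says that a third dimension in $N$ saves one more square. Our proof does not use these results.

Second, studying the differential of the map $(q_i)\mapsto\sum_iq_i^2$ goes back to Hilbert \cite{Hil88}. The linear functionals that annihilate its image are central in \cite{Sch17,BDS24}, which are the works closest to ours. They analyze these functionals through Gorenstein ideals in small degrees. We use instead an inequality valid in all degrees (Corollary \ref{cor: count}) and an induction on subspaces. The lower bound in Section \ref{sec: lower} follows Scheiderer's idea of prescribing real zeros \cite{Sch17}, and for $m=1$ it is his result.

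Third, testing second order optimality on syzygies is a technique from the study of spurious local minima in sum of squares problems \cite{LYP23,BSVZ24}. The sequence of vector bundles in Lemma \ref{lem: rankone} is a degenerate monad of a type familiar from the theory of bundles on the projective plane \cite{OSS80}.

\subsection{Notation}\label{sec: notation}
In Sections \ref{sec: open} to \ref{sec: proof}, the spaces $N,W,V$ are as in Theorem \ref{thm: general}, and
\[
n=\dim V,\qquad j=\dim W,\qquad r=n-j.
\]
A linear map and the map it induces on symmetric squares are denoted by the same letter. A subscript $\complex$ denotes complexification. Bilinear forms are extended to it bilinearly.

\paragraph{Primal objects}
Let $E=S^2V/L(W)$, and let $\Amap:S^2V\to E$ be the quotient map. The image of the PSD cone under $\Amap$ is a convex cone $\Sigma$ with nonempty interior. For $F=(q_1,\dots,q_r)$ and $H=(h_1,\dots,h_r)$ in $V^r$, the Burer--Monteiro map and its derivative are
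\[
\Phi(F)=\Amap\Big(\sum_{i=1}^rq_i\odot q_i\Big),\qquad D\Phi_F(H)=2\Amap\Big(\sum_{i=1}^rq_i\odot h_i\Big).
\]
Set $\Sigma_r=\Phi(V^r)\subset\Sigma$. Theorem \ref{thm: general} asserts that $\Sigma_r=\Sigma$.

Both sets are semialgebraic. If $\Phi(F)=0$, then $\sum_iq_i^2=0$ as a polynomial, and so $F=0$. Since $\Phi$ is homogeneous, it is proper. Hence $\Sigma_r$ is closed.

\paragraph{Dual objects}
A symmetric bilinear form $Z$ on $V$ is \emph{admissible} if
\begin{equation}\label{eq: admissible}
Z(aw,a'w')=Z(a'w,aw')\qquad\text{for all }a,a'\in N,\ w,w'\in W.
\end{equation}
Admissible forms are exactly the linear functionals on $E$, through $\inprod{Z}{\Amap(u\odot v)}=Z(u,v)$. A \emph{multiplier at $F$} is an admissible form that annihilates the range of $D\Phi_F$. Equivalently, it is an admissible form whose kernel contains $q_1,\dots,q_r$.

\section{Low rank solutions exist on an open set}\label{sec: open}
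In this section, we show that $\Sigma_r$ has nonempty interior. This is where we need the hypothesis $j\ge2$.

\begin{lemma}\label{lem: open}
There is a linear map $\pi:V\to\reals^j$ such that $\pi(L(W))=S^2\reals^j$. Consequently, $\Sigma_r$ has nonempty interior in $E$.
\end{lemma}

\begin{proof}
We construct $\pi$ by induction on $j$. Fix a monomial order. Choose a basis $a_1,a_2,a_3$ of $N$ with strictly decreasing leading monomials, and a basis $w_1,\dots,w_j$ of $W$ with strictly increasing leading monomials. Define
\[
W'=\spn\{w_1,\dots,w_{j-1}\},\qquad V'=NW'+\spn\{a_2w_j,a_3w_j\},\qquad T=a_2W'+a_3W'\subset V'.
\]
Comparing leading monomials gives $a_1w_j\notin V'$ and $a_2w_{j-1}\notin a_3W'$. The second fact shows $\dim T\ge j$.

\paragraph{Minors that avoid $a_1w_j$}
If $j\ge3$, let $L'=L(W')$. If $j=2$, let $L'$ be the span of the minor
\[
(a_2w_1)\odot(a_3w_2)-(a_3w_1)\odot(a_2w_2).
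\]
This minor is nonzero: the symmetric algebra of $V$ has unique factorization, and $a_2w_1$ is proportional to neither $a_3w_1$ nor $a_2w_2$.

In both cases $L'\subset S^2V'\cap L(W)$, and some linear map $V'\to\reals^{j-1}$ sends $L'$ onto $S^2\reals^{j-1}$. For $j\ge3$, this is the induction hypothesis. For $j=2$, it holds because a nonzero quadratic form on the dual of $V'$ is nonzero at some point.

Let $e_j$ be the last standard basis vector of $\reals^j$. Each of the conditions
\begin{equation}\label{eq: pi0}
\pi_0(L')+e_j\odot\reals^j=S^2\reals^j,\qquad \pi_0(T)=\reals^j
\end{equation}
therefore holds on a nonempty Zariski open set of linear maps $\pi_0:V'\to\reals^j$. Fix a map $\pi_0$ that satisfies both.

\paragraph{Minors that involve $a_1w_j$}
For $\tau>0$, extend $\pi_0$ to a map $\pi_\tau$ on $V$ with $\pi_\tau(a_1w_j)=\tau e_j$. For $a\in\{a_2,a_3\}$ and $k<j$,
\[
\tau^{-1}\pi_\tau\big((a_1w_j)\odot(aw_k)-(aw_j)\odot(a_1w_k)\big)\longrightarrow e_j\odot\pi_0(aw_k)\qquad\text{as }\tau\to\infty.
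\]
By \eqref{eq: pi0}, these limits and $\pi_0(L')$ together span $S^2\reals^j$. Spanning is an open condition, so $\pi=\pi_\tau$ works for large $\tau$.

\paragraph{Nonempty interior}
The map $\pi$ must be onto, so its kernel has a basis $F=(q_1,\dots,q_r)$. A multiplier at $F$ descends to a symmetric form on $\reals^j$ that annihilates $\pi(L(W))=S^2\reals^j$. Hence it is zero. Thus $D\Phi_F$ is onto, and $\Phi(F)$ is an interior point of $\Sigma_r$.
\end{proof}

\section{Boundary multipliers are generically unique}\label{sec: generic}
Suppose $\Sigma_r\neq\Sigma$. We show that a generic point of the wall between $\Sigma_r$ and the rest of $\Sigma$ has one multiplier up to scale, shared by all of its factorizations.

\begin{proposition}\label{prop: generic}
If $\Sigma_r\ne\Sigma$, there are a point $b\in\Sigma_r$ and an \emph{indefinite} admissible form $Z$ such that the following hold for every $F=(q_1,\dots,q_r)$ with $\Phi(F)=b$.
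\begin{enumerate}
\item[(a)] The multipliers at $F$ are exactly the scalar multiples of $Z$.
\item[(b)] If $D\Phi_F(H)=0$, then $\sum_{i=1}^rZ(h_i,h_i)\ge0$.
\item[(c)] The polynomials $q_1,\dots,q_r$ are linearly independent.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega$ be the interior of $\Sigma$, and let $O=\Omega\setminus\Sigma_r$. Since $\Sigma_r$ is closed and $\Omega$ is dense in $\Sigma$, the set $O$ is open and nonempty. By Lemma \ref{lem: open}, it is not dense in $\Omega$.

Lemma \ref{lem: wall} in the appendix now gives a smooth semialgebraic hypersurface $S\subset\Omega\cap\partial O$ and an open set $D$ that $S$ cuts into two sides, one of which lies in $O$. Call that side $D_-$. Since $O$ is open, we have $S\subset\Omega\setminus O\subset\Sigma_r$.

\paragraph{Choice of $b$ and $Z$}
The semialgebraic set $\Phi^{-1}(S)$ is a finite union of smooth manifolds. By Sard's theorem, there is a point $b\in S\cap D$ that is a regular value of the restriction of $\Phi$ to each of these manifolds, viewed as a map into $S$. Thus the range of $D\Phi_F$ contains the tangent hyperplane $T_bS$ for every $F\in\Phi^{-1}(b)$.

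Let $Z$ be a linear functional on $E$ that vanishes on $T_bS$ and is negative on vectors pointing from $b$ into $D_-$.

\paragraph{Uniqueness}
If $D\Phi_F$ were onto, then $b$ would be an interior point of $\Sigma_r$. This is impossible, as $b\in\partial O$. So the range of $D\Phi_F$ equals $T_bS$, which proves (a).

\paragraph{Second order condition}
If $D\Phi_F(H)=0$, then $b+t\Phi(H)=\Phi(F+\sqrt t\,H)\in\Sigma_r$ for all $t\ge0$. This ray does not enter $D_-$. Hence $\inprod{Z}{\Phi(H)}\ge0$, which is (b).

\paragraph{Indefiniteness and full rank}
Since $2b=D\Phi_F(F)$, we have $\inprod Zb=0$. As $b$ is interior to $\Sigma$ and $Z\neq0$, the functional $Z$ takes both signs on $\Sigma$. So the form $Z$ is indefinite.

Finally, suppose $\sum_ic_iq_i=0$ with $c\ne0$. For any $v\in V$, the tuple $H=(c_1v,\dots,c_rv)$ satisfies $D\Phi_F(H)=0$. Then (b) gives $Z(v,v)\ge0$ for all $v$, a contradiction. This proves (c).
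\end{proof}

\section{Unique multipliers obey a dimension inequality}\label{sec: count}
We now derive a necessary condition for a multiplier to be unique. It plays the part that the count of constraints plays in the matrix completion example of \cite{DU21}.

Let $\bV$ be a real vector space of dimension $\rho\ge1$, with a nondegenerate symmetric bilinear form $Z$.

\begin{definition}[Compatible subspace]
A subspace $B\subset\Hom(N,\bV)$ is \emph{compatible} if
\[
Z\big(u(a),u'(a')\big)=Z\big(u(a'),u'(a)\big)\qquad\text{for all }u,u'\in B,\ a,a'\in N.
\]
\end{definition}

\begin{lemma}\label{lem: rankone}
If $B$ is compatible and $\dim B\ge\rho$, then $B_\complex$ contains a map of rank one.
\end{lemma}

\begin{proof}
After passing to a subspace, we may assume $\dim B=\rho$. The two dimensional subspaces of $N_\complex$ form a complex projective plane. Let $\mathcal S$ be the tautological bundle of rank two on this plane, and let $\mathcal Q=\mathcal S^*$. The integral cohomology ring of the plane is $\mathbf Z[\eta]/(\eta^3)$, where $\eta$ is the first Chern class of the line bundle $N_\complex/\mathcal S$. The total Chern classes of $\mathcal Q$ and $\Lambda^2\mathcal Q$ are
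\[
c(\mathcal Q)=(1-\eta)^{-1}=1+\eta+\eta^2,\qquad c(\Lambda^2\mathcal Q)=1+\eta.
\]
The bundle $\Hom(\mathcal S,\bV_\complex)\cong\mathcal Q^{\oplus\rho}$ has rank $2\rho$. It carries a skew pairing with values in $\Lambda^2\mathcal Q$,
\[
\omega(u,u')(a\wedge a')=Z\big(u(a),u'(a')\big)-Z\big(u(a'),u'(a)\big).
\]
This pairing is nondegenerate on every fiber, because $Z$ is nondegenerate.

Suppose $B_\complex$ contains no map of rank one. Then no nonzero element of $B_\complex$ vanishes on a two dimensional subspace of $N_\complex$. So restriction embeds the trivial bundle with fiber $B_\complex$ as a subbundle of $\mathcal Q^{\oplus\rho}$. By compatibility, $\omega$ vanishes on this subbundle. Its rank is half of the total rank, so it equals its own orthogonal complement. Pairing with it gives an exact sequence of vector bundles
\[
0\longrightarrow B_\complex\otimes\mathcal O\longrightarrow\mathcal Q^{\oplus\rho}\longrightarrow B_\complex^*\otimes\Lambda^2\mathcal Q\longrightarrow0,
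\]
where $\mathcal O$ is the trivial line bundle. The Whitney formula gives $(1+\eta+\eta^2)^\rho=(1+\eta)^\rho$. But the coefficients of $\eta^2$ on the two sides differ by $\rho\ge1$, a contradiction.
\end{proof}

To apply the lemma, let $Z$ be a nonzero admissible form on $V$, and set
\begin{equation}\label{eq: quotient}
K=\ker Z,\qquad \bV=V/K,\qquad \rho=\dim\bV.
\end{equation}
The form $Z$ descends to a nondegenerate form on $\bV$. When we apply a form or functional on $\bV$ to an element of $V$, we mean its class modulo $K$. Each $w\in W$ defines a map $u_w\in\Hom(N,\bV)$, and we set
\begin{equation}\label{eq: B0}
u_w(a)=aw\bmod K,\qquad B_0=\{u_w: w\in W\}.
\end{equation}
By \eqref{eq: admissible}, the subspace $B_0$ is compatible.

\begin{corollary}\label{cor: count}
Let $Z$ be an indefinite admissible form. Suppose every admissible form whose kernel contains $K$ is a multiple of $Z$. Then the following hold.
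\begin{enumerate}
\item[(i)] If a linear map $\varphi:\bV\to\complex$ satisfies $\varphi(aw)\varphi(a'w')=\varphi(a'w)\varphi(aw')$ for all $a,a'\in N$ and $w,w'\in W$, then $\varphi=0$.
\item[(ii)] Every compatible subspace $B\supset B_0$ satisfies $\dim B\le\rho-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), the real and imaginary parts of the form $\varphi\otimes\varphi$ are admissible, and their kernels contain $K$. So $\varphi\otimes\varphi$ is a complex multiple of $Z$. It has rank at most one, while the indefinite form $Z$ has rank at least two. Hence $\varphi=0$.

For (ii), suppose $\dim B\ge\rho$. By Lemma \ref{lem: rankone}, $B_\complex$ contains a map $a\mapsto p(a)v$, with $p\ne0$ a linear functional and $0\ne v\in\bV_\complex$. Let $\varphi=Z(v,\cdot)$, which is nonzero. Compatibility of this map with $u_w$ reads
\[
p(a)\varphi(a'w)=p(a')\varphi(aw).
\]
Fix $a'$ with $p(a')\ne0$ and set $\psi(w)=\varphi(a'w)/p(a')$. Then $\varphi(aw)=p(a)\psi(w)$ for all $a$ and $w$. So $\varphi$ satisfies the identity in (i), a contradiction.
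\end{proof}

\section{Low rank solutions exist for every feasible instance}\label{sec: proof}
We are ready to prove the rank bound. The dimension inequality lets us remove a square by induction, except in one borderline case. In that case, the second order condition forces the multiplier to be PSD.

\begin{proof}[Proof of Theorem \ref{thm: general}]
Fix $N$. Suppose the theorem fails, and take a counterexample $(V,W)$ with $n=\dim V$ as small as possible. Then $\Sigma_r\ne\Sigma$. Let $b$ and $Z$ be given by Proposition \ref{prop: generic}, and pick $F=(q_1,\dots,q_r)$ with $\Phi(F)=b$. We use the notation \eqref{eq: quotient} and \eqref{eq: B0}.

By Proposition \ref{prop: generic}(a) and (c), the $q_i$ are linearly independent elements of $K$. Hence
\begin{equation}\label{eq: rho}
\rho=n-\dim K\le n-r=j.
\end{equation}
An admissible form whose kernel contains $K$ is a multiplier at $F$, so it is a multiple of $Z$. Thus Corollary \ref{cor: count} applies.

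Let $W_K=\{w\in W: Nw\subset K\}$. This is the kernel of the map $w\mapsto u_w$. By Corollary \ref{cor: count}(ii) and \eqref{eq: rho},
\begin{equation}\label{eq: WK}
\dim W_K=j-\dim B_0\ge j-\rho+1\ge1.
\end{equation}

\paragraph{Removing a square when $\dim W_K\ge2$}
We have $NW_K\subset K$ and $\dim K<n$. By minimality, the theorem holds for the pair $(K,W_K)$. So $\sum_iq_i\odot q_i\in S^2K$ is congruent modulo $L(W_K)\subset L(W)$ to a PSD matrix of rank at most
\[
\dim K-\dim W_K\le(n-\rho)-(j-\rho+1)=r-1.
\]
Hence $b=\Phi(F')$ for a tuple $F'$ with a zero entry. This contradicts Proposition \ref{prop: generic}(c).

\paragraph{The borderline case}
From now on, $\dim W_K=1$. Both inequalities in \eqref{eq: WK} are then equalities, so
\[
\rho=j,\qquad \dim B_0=\rho-1,\qquad K=\spn\{q_1,\dots,q_r\}.
\]
Let $w_0$ span $W_K$. Give $K$ the inner product in which $q_1,\dots,q_r$ are orthonormal. The subspace $Nw_0\subset K$ has dimension three, so $N$ has a basis $a_1,a_2,a_3$ for which $a_1w_0,a_2w_0,a_3w_0$ are orthonormal. Replacing $F$ by another orthonormal basis of $K$ does not change $\sum_iq_i\odot q_i$. We may therefore assume
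\[
q_i=a_iw_0,\qquad i=1,2,3.
\]
Use this basis of $N$ to identify $\Hom(N,\bV)$ with $\bV^3$, so that $u_w=(a_1w,a_2w,a_3w)$. Equip $\bV^3$ with the nondegenerate symmetric form
\[
[u,u']=\sum_{i=1}^3Z(u_i,u_i').
\]
We will show that this form is PSD. This contradicts the indefiniteness of $Z$.

\paragraph{A subspace on which the form is PSD}
For $w\in W$ and distinct $i,k\in\{1,2,3\}$, let $h^{ik}(w)\in V^3$ have entry $a_kw$ in position $i$, entry $-a_iw$ in position $k$, and zero in the remaining position. Padded with zeros to length $r$, this tuple lies in the kernel of $D\Phi_F$, because
\[
(a_iw_0)\odot(a_kw)-(a_kw_0)\odot(a_iw)\in L(W).
\]
Let $C\subset\bV^3$ be the span of the classes of all the $h^{ik}(w)$. By Proposition \ref{prop: generic}(b), the form $[\cdot,\cdot]$ is PSD on $C$.

\paragraph{The orthogonal complement of $C$ is $B_0$}
A vector $u\in\bV^3$ is orthogonal to $C$ if and only if
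\[
Z(u_i,a_kw)=Z(u_k,a_iw)\qquad\text{for all }i,k\text{ and all }w\in W.
\]
This is the compatibility condition between $u$ and every $u_w$. In particular, $B_0\subset C^\perp$. The compatibility condition between $u$ and itself always holds, since $Z$ is symmetric. So for any $u\in C^\perp$, the subspace $B_0+\reals u$ is compatible. Since $\dim B_0=\rho-1$, Corollary \ref{cor: count}(ii) forces $u\in B_0$. Thus $C^\perp=B_0$, and by nondegeneracy $B_0^\perp=C$.

\paragraph{The form is positive definite on $B_0$}
For $\{i,k,l\}=\{1,2,3\}$ and $w,w'\in W$, we have
\begin{equation}\label{eq: products}
\begin{aligned}
{[h^{ik}(w),h^{ik}(w')]}&=Z(a_iw,a_iw')+Z(a_kw,a_kw'),\\
{[h^{ik}(w),h^{il}(w')]}&=Z(a_kw,a_lw').
\end{aligned}
\end{equation}
The first identity gives
\[
[u_w,u_w]=\frac12\sum_{i<k}[h^{ik}(w),h^{ik}(w)]\ge0.
\]
Suppose $[u_w,u_w]=0$. Then each $h^{ik}(w)$ is a null vector of a form that is PSD on $C$, so it is orthogonal to all of $C$. Hence every expression in \eqref{eq: products} vanishes, for every $w'$. The first line, taken for the three pairs $\{i,k\}$, gives $Z(a_iw,a_iw')=0$ for each $i$. The second line gives $Z(a_kw,a_lw')=0$ for $k\ne l$.

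So for each $i$, the functional $Z(a_iw,\cdot)$ vanishes on $NW$. By Corollary \ref{cor: count}(i), it is zero. Thus $a_iw\in K$ for each $i$, and $u_w=0$.

\paragraph{Conclusion}
Since the form is positive definite on $B_0$, we have an orthogonal direct sum
\[
\bV^3=B_0\oplus B_0^\perp=B_0\oplus C.
\]
The form is PSD on both summands, so it is PSD on $\bV^3$. Hence $Z$ is PSD, which contradicts Proposition \ref{prop: generic}.
\end{proof}

\section{A primal simple SDP attains the bound}\label{sec: lower}
In this section, $V=\bigoplus_{i=1}^m\xi_iR_{d_i}$. We set $z=1$, so $R_d$ is the space of polynomials in $x,y$ of degree at most $d$.

Choose real numbers $\alpha_{i,u}$, for $1\le i\le m$ and $1\le u\le d_i$, all distinct. For $0\le k\le d_i$ and $t\geq 0$, define
\[
P_{i,k}(x)=\prod_{u=1}^k(x-\alpha_{i,u}),\qquad Q_t(y)=\prod_{v=1}^t(y-v).
\]
Our instance is given by
\[
q_{i,t}=\xi_iP_{i,d_i-t}Q_t\quad(0\le t\le d_i),\qquad X_\star=\sum_{i,t}q_{i,t}\odot q_{i,t},\qquad f_\star=\mu(X_\star).
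\]

\begin{proposition}\label{prop: lower}
The matrix $X_\star$ has rank $\sum_i(d_i+1)$, and it is the only solution of \eqref{gram} for $f=f_\star$.
\end{proposition}

\begin{proof}
We build a strictly complementary dual certificate, and then check that $\mu$ is injective on the face that it exposes.

\paragraph{Strict complementarity}
Let $\Gamma_i$ be the triangular grid $\{(\alpha_{i,u},v): u,v\ge1,\ u+v\le d_i+1\}$. For $g=\sum_i\xi_ig_i$ and $g'=\sum_i\xi_ig_i'$ in $V$, define the PSD form
\[
Z_\star(g,g')=\sum_{i=1}^m\sum_{p\in\Gamma_i}g_i(p)g_i'(p).
\]
This is a sum of point evaluations of the polynomial $gg'$. So $\inprod{Z_\star}{X}$ depends only on $\mu(X)$.

The products $P_{i,k}Q_t$ with $k+t\le d_i$ form a basis of $R_{d_i}$. Such a product is nonzero at $(\alpha_{i,u},v)$ exactly when $u>k$ and $v>t$. Hence the products with $k+t=d_i$ vanish on $\Gamma_i$. Match the others with the points of $\Gamma_i$ by $(u,v)=(k+1,t+1)$, and order them by $k+t$. Their evaluation matrix is then triangular with nonzero diagonal.

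It follows that the $q_{i,t}$ form a basis of $K_\star:=\ker Z_\star$. In particular, $\rank(X_\star)=\sum_i(d_i+1)$ and $\rank(X_\star)+\rank(Z_\star)=\dim V$.

\paragraph{Uniqueness}
Any solution $X$ satisfies $\inprod{Z_\star}{X}=\inprod{Z_\star}{X_\star}=0$, and so $X\in S^2K_\star$. It remains to show that $\mu$ is injective on $S^2K_\star$.

Take a symmetric matrix, indexed by the $q_{i,t}$, in the kernel of $\mu$. Fix $i,k\in\{1,\dots,m\}$, and let $(c_{ts})$ be the block with rows $q_{i,t}$ and columns $q_{k,s}$. The coefficient of $\xi_i\xi_k$ gives
\begin{equation}\label{eq: relation}
\sum_{t=0}^{d_i}\sum_{s=0}^{d_k}c_{ts}\,P_{i,d_i-t}\,P_{k,d_k-s}\,Q_tQ_s=0.
\end{equation}
Suppose the block is nonzero, and let $\tau$ be the least value of $\min(t,s)$ with $c_{ts}\ne0$. For $t>\tau$, the polynomial $Q_t/Q_\tau$ has a simple zero at $y=\tau+1$. Let $\gamma_t\ne0$ be its derivative there.

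Divide \eqref{eq: relation} by $Q_\tau^2$ and expand around $y=\tau+1$. The constant term gives $c_{\tau\tau}=0$. The linear term gives $P_{i,d_i-\tau}\,G_1+P_{k,d_k-\tau}\,G_2=0$, where
\[
G_1=\sum_{s>\tau}c_{\tau s}\gamma_sP_{k,d_k-s},\qquad G_2=\sum_{t>\tau}c_{t\tau}\gamma_tP_{i,d_i-t}.
\]
If $i=k$, then $G_1=G_2$ by symmetry, so both vanish. If $i\ne k$, then $P_{i,d_i-\tau}$ and $P_{k,d_k-\tau}$ are coprime. So $P_{k,d_k-\tau}$ divides $G_1$, which has smaller degree. Again $G_1=G_2=0$.

The polynomials in each of the two sums have distinct degrees. Hence all $c_{\tau s}$ and all $c_{t\tau}$ vanish, contradicting the choice of $\tau$.
\end{proof}

If we view \eqref{gram} as an SDP with zero cost and constraint map $\mu:S^2V\to\mu(S^2V)$, then $Z_\star$ is an optimal dual slack. So the proof shows that this instance is primal simple. We can now prove the two theorems stated at the start.

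\begin{proof}[Proof of Theorems \ref{thm: ternary} and \ref{thm: matrix}]
Proposition \ref{prop: lower} gives $\py(V)\ge\sum_i(d_i+1)$. For the upper bound, take $N=R_1$ and $W=\bigoplus_i\xi_iR_{d_i-1}$, with $R_{-1}=0$. Then $\dim N=3$, $NW\subset V$, and
\[
\dim W=\sum_{i=1}^m\frac{d_i(d_i+1)}2\ge\sum_{i=1}^md_i\ge2.
\]
Theorem \ref{thm: general} gives $\py(V)\le\dim V-\dim W=\sum_i(d_i+1)$. This proves Theorem \ref{thm: matrix}. Theorem \ref{thm: ternary} is the case $m=1$.
\end{proof}

\section{Discussion and conclusion}
We have determined the Pythagoras numbers of ternary forms and of matrices of ternary forms in all degrees. As a consequence, in any optimization problem, the constraint that a bivariate polynomial of degree at most $2d$, $d\ge2$, be a sum of squares can be factored with $d+1$ columns without changing the set of feasible polynomials. No smaller width has this property.

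The result concerns the existence of low rank solutions. Our argument uses the second order condition only at generic boundary points. It does not show that the Burer--Monteiro formulation of width $d+1$ is free of spurious second order stationary points, and it does not give an efficient algorithm for finding a shortest decomposition.

Theorem \ref{thm: general} applies in any number of variables. For forms of large degree in four or more variables, however, it is weaker than the general SDP rank bound. The exact Pythagoras numbers in that range remain open. The argument of Section \ref{sec: generic} applies whenever sums of $r$ squares fill an open set, so a natural next step is to find the right analogue of Corollary \ref{cor: count}.

\appendix
\section{Lemma for Section \ref{sec: generic}}
We use two standard facts from \cite[Sections 2.8 and 2.9]{BCR98}. Every semialgebraic set is a finite disjoint union of smooth semialgebraic submanifolds. Every nonempty semialgebraic set $Y$ satisfies $\dim(\overline Y\setminus Y)<\dim Y$.

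\begin{lemma}\label{lem: wall}
Let $\Omega\subset\reals^M$ be open, convex and semialgebraic. Let $O\subset\Omega$ be open, semialgebraic, nonempty, and not dense in $\Omega$. Then there are a smooth semialgebraic hypersurface $S\subset\Omega\cap\partial O$ and an open set $D\subset\Omega$ with the following property. The pair $(D,S\cap D)$ is diffeomorphic to a ball with its equatorial hyperplane section, and one of the two components of $D\setminus S$ lies in $O$.
\end{lemma}

\begin{proof}
Let $Y=\Omega\cap\partial O$. Since $Y\subset\overline O\setminus O$, we have $\dim Y\le M-1$. The set $\Omega\setminus Y$ is the disjoint union of the nonempty open sets $O$ and $\Omega\setminus\overline O$, so it is disconnected. A finite union of submanifolds of codimension at least two cannot disconnect $\Omega$, because a generic path between two points outside it avoids it. Hence $\dim Y=M-1$.

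Write $Y$ as a finite disjoint union of smooth semialgebraic submanifolds, and let $S$ be one of dimension $M-1$. For any other piece $S'$, the set $S\cap\overline{S'}\subset\overline{S'}\setminus S'$ has dimension less than $M-1$. So some point of $S$ lies in the closure of no other piece. Take a small submanifold chart $D\subset\Omega$ around this point, so that $Y\cap D=S\cap D$ is an equatorial section of $D$.

Each component of $D\setminus S$ is connected and misses $\partial O$. So it either lies in $O$ or is disjoint from $O$. Since $D$ meets $\partial O$, it meets $O$, while $S$ does not. Hence at least one component lies in $O$.
\end{proof}

\end{document}
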